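\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{rem}{Remark}[section]
\newcommand{\pa}{\partial}
\newcommand{\ta}{\theta}
\newcommand{\vt}{\vartheta}
\newcommand{\vs}{\varsigma}
\newcommand{\ep}{\varepsilon}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\sS}{\mathsf{S}}
\DeclareMathOperator{\sech}{sech}
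\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title{Flexible real analytic closed surfaces of every genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section*{Introduction}

A bending of a surface $S$ is a continuous family of embeddings $R_t:S\to\R^3$ that induce the same first fundamental form. We prove that in every genus there is a closed, embedded, real analytic surface with a bending that is analytic in the point and in $t$, and along which the enclosed volume changes. The surface can be taken isotopic to the boundary of any given handlebody, knotted or not. It follows that every closed orientable surface carries an analytic metric with a continuum of noncongruent analytic isometric embeddings in $\R^3$.

Surfaces with boundary are often nonrigid. Meziani \cite{Me} showed this for simply connected surfaces of positive curvature with isolated planar points, by integrating the field of asymptotic directions. Whether a closed surface can be bent is a question that goes back to Euler (see \cite[Problem 50]{Y} and \cite[Problem 1.1]{Gh}). Ovaloids \cite{CV1} and analytic tight surfaces \cite{Al} are rigid, although some closed surfaces of revolution have infinitesimal bendings \cite{CV2}. Flexible polyhedra exist \cite{Co}, and their volume is constant \cite{Sa}. Isometric noncongruent surfaces are known among analytic immersed tori \cite{BHS} and among smooth tight surfaces \cite{GQRZ}, but these examples do not come with a bending. The closest result is a preprint of Hu \cite{Hu}, which we know from the account in \cite{ARS}. It announces a flexible $C^\infty$ sphere that contains planar pieces and so is not analytic.

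No open piece of an analytic surface stays rigid during a nontrivial bending. Handles therefore cannot be added to a finished example. They have to bend too, and each brings regions of negative curvature with their own small divisors. We start from a long thin surface of revolution, whose bending equations are nearly linear, and attach the handles near one tip. We straighten the asymptotic directions in every region of negative curvature. The linearized problem then has finitely many obstructions, which are analytic functions of $t$. They must be removed by a change of metric that does not depend on $t$. This is possible because, for complex $t$, the surface acquires a moving fold, at which the metric acts on the obstructions with only a finite loss of derivatives. A Nash--Moser iteration as in \cite{Ze} completes the construction.

The separation of variables in Section 1 is Cohn-Vossen's \cite{CV2}. The variable $y$, the P\"oschl--Teller potentials and the angle swept by the asymptotic curves are used in \cite{ARS} to prove rigidity, and this angle also enters \cite{Hu}. Section 6 is modeled on Kapteyn's expansions \cite[Ch.~17]{Wa} and on the use of peak functions in integral formulas of several complex variables.

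\section{A belt of negative curvature and its asymptotic directions}

Throughout, $d$ is a fixed integer that bounds the losses of derivatives. It will be increased finitely many times. Let $\T=\R/2\pi\Z$ and $\alpha=1+2/\sqrt5$. For an integer $n\ge2$ put
\begin{equation}\label{q}
q(y)=1-\frac{\alpha+1}{\alpha}\sech^2\frac{ny}{\alpha},\qquad
\psi(y)=\sech^\alpha\frac{ny}{\alpha}.
\end{equation}
Then $\psi''=n^2q\psi$ and $q>-1$. The function $q$ is negative exactly on an interval $(-y_0,y_0)$, with $y_0<2/n$. We call $\T\times[-y_0,y_0]$ the \emph{belt}. We have
\begin{equation}\label{angle}
\int_{-y_0}^{y_0}\sqrt{-q}\,dy=\frac{\pi}{n}\left(\sqrt{\alpha(\alpha+1)}-\alpha\right)=\frac{\pi}{n\sqrt5}.
\end{equation}

\begin{prop}\label{gap}
For integers $k\ge1$ let $P_k=-\pa_y^2+k^2q$ act in $L^2(\R)$. Then $P_1$ is positive and the kernel of $P_n$ is spanned by $\psi$. The $P_k$ with $k\ne n$ have uniformly bounded inverses.
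\end{prop}

\begin{proof}
Put $h=k/n$ and define $l>0$ by $l(l+1)=\alpha(\alpha+1)h^2$. The spectrum of $P_k$ consists of $[k^2,\infty)$ and of the eigenvalues $(n/\alpha)^2(\alpha^2h^2-(l-j)^2)$, for integers $0\le j<l$ (see \cite[\S23]{LL}). Up to a factor lying between two positive constants, the $j$th eigenvalue equals
\[
E=j(j+1)-\alpha h(h-1-2j)=(J-ph)\big(J+(p+2\alpha)h\big)-\tfrac14,
\]
where $J=j+\frac12$ and $p=1/\sqrt5$. So $E>0$ if $h<1$. As $\alpha$ is irrational, $E=0$ only for $j=0$, $h=1$. If $E\to0$ along a sequence with $k\to\infty$, then $J/h\to p$ and
\[
J^2-\frac{h^2}5\longrightarrow\frac{p}{4(p+\alpha)}=\frac1{4(3+\sqrt5)}.
\]
This is impossible, since the left side lies in $(20n^2)^{-1}\Z$.
\end{proof}

Let $r$ be the even solution of $r''=qr$ with $r(0)=1$. Since $P_1$ is positive, $r>0$ and $r\sim r_\infty e^{|y|}$ with $r_\infty>0$. Put $m=r'/r$, $\rho=1/r$ and $\zeta=\int_0^y\rho^2$. Then $\rho^3\rho_{\zeta\zeta}=-q$, so the surface of revolution
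\begin{equation}\label{rev}
(\rho(y)\cos x,\ \rho(y)\sin x,\ \zeta(y))
\end{equation}
has the asymptotic directions $dx^2+q\,dy^2=0$. They are the characteristics of the contravariant tensor $a_0=q\,\pa_x^2+\pa_y^2$.

For a symmetric tensor $a$ on the belt with $a^{22}\ne0$, put
\[
\cC(a)=\big(a^{12}/a^{22},\ a^{11}/a^{22}-q\big).
\]
This vanishes exactly when $a$ is a multiple of $a_0$. Differentiating along the flow of $V=\xi\pa_x+\eta\pa_y$ at $a=a_0$ gives
\[
\cD V=\big(-\xi_y-q\eta_x,\ q'\eta+2q(\eta_y-\xi_x)\big).
\]
For $F=(F_1,F_2)$ let $\ell(F)$ be the integral of $F_2|q|^{-1/2}$ over the belt.

\begin{prop}\label{conf}
We have $\ell\circ\cD=0$. If $\ell(F)=0$, the equation $\cD V=F$ is solved on the belt by a linear operator that commutes with $\pa_x$ and satisfies $\|V\|_{C^s}\le C_s\|F\|_{C^{s+d}}$.
\end{prop}

\begin{proof}
With $v=\sqrt{-q}$ and $\chi=v\eta$, the equation reads
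\[
\xi_y=v\chi_x-F_1,\qquad \chi_y=v\xi_x-F_2/(2v),\qquad \chi|_{y=\pm y_0}=0.
\]
Integration of the second equation gives $\ell(F)=0$. Consider the frequency $k$ in $x$. The homogeneous system is unitary. By \eqref{angle}, its solution that starts from $(\xi,\chi)=(1,0)$ at $-y_0$ has $|\chi(y_0)|=|\sin(k\pi/(n\sqrt5))|$, which is at least $c/|k|$ if $k\ne0$. So the boundary conditions can be met with $|\xi|\le C|k|\sup|F|$. For $k=0$ they can be met because $\ell(F)=0$.

Near an end point $y_*$ we have $\eta=v^{-1}\int_{y_*}^y(ikv\xi-F_2/(2v))$. Rescaling the interval of integration to $[0,1]$ shows that $f\mapsto v^{-1}\int_{y_*}^yf/v$ and $f\mapsto v^{-3}\int_{y_*}^yvf$ are bounded on each $C^s$. Hence $f\mapsto v^{-1}\int_{y_*}^yvf$ maps $C^s$ to $C^{s+1}$. Each derivative of $V$ in $y$ thus costs one factor $k$ or one derivative of $F$. We conclude by summing over $k$.
\end{proof}

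\section{Equations of the isometric embeddings}

We need a form of the equations that remains regular when the surface folds. It is classical; see \cite{BGG} for systems of this type. Let $g$ be a metric on an oriented surface $M$, and let $P$ be the five dimensional manifold of isometric linear maps $T_pM\to\R^3$. Take a local orthonormal coframe $\omega_1,\omega_2$, with $d\omega_1=\omega_{12}\wedge\omega_2$ and $d\omega_2=\omega_1\wedge\omega_{12}$. Let $e_1,e_2$ be the images of the dual frame, $N$ their unit normal, and $\tau_i=e_i\cdot dN$. The forms
\[
\mathbf w=\omega_1e_1+\omega_2e_2,\qquad \vt=de_1\cdot e_2-\omega_{12},\qquad \Psi=\omega_1\wedge\tau_1+\omega_2\wedge\tau_2
\]
and $\Psi'=\omega_1\wedge\tau_2-\omega_2\wedge\tau_1$ are globally defined on $P$. With $K$ the curvature of $g$, they satisfy
\begin{equation}\label{str}
\begin{gathered}
d\mathbf w=\vt\wedge(\omega_1e_2-\omega_2e_1)+\Psi N,\qquad d\Psi=\vt\wedge\Psi',\\
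d\vt=K\omega_1\wedge\omega_2-\tau_1\wedge\tau_2,\qquad d\vt\wedge\Psi=0.
\end{gathered}
\end{equation}
Let $U:M\to P$ be a map and $A:M\to M$ its projection. Suppose that
\begin{equation}\label{roll}
U^*\vt=0,\qquad U^*\Psi=0,
\end{equation}
that $A$ is a diffeomorphism, and that $U^*\mathb f w$ has no periods. Then $U^*\mathbf w=d(R\circ A)$ for an isometric immersion $R$ of $(M,g)$. We shall also consider complex valued $U$, for which $A$ may have critical points.

\medskip\noindent\emph{The linearized operator.}
Let $U$ be any map, not necessarily a solution. Let $\Xi$ be the field of rotations about $N$ with $\vt(\Xi)=1$. Choose along $U$ a field of planes $\cN\subset\ker\vt$ such that $v\mapsto\pi=U^*\iota_v\Psi$ maps $\cN$ isomorphically onto $T^*M$. Define an endomorphism $\sS$ of $T^*M$ by $U^*\iota_vd\vt=\sS\pi$. For a vector field $V$ on $M$ and the variation
\begin{equation}\label{var}
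\dot U=dU(V)+\phi\,\Xi+v,
\end{equation}
Cartan's formula shows that the variation of $(U^*\vt,U^*\Psi)$ is
\begin{equation}\label{lin}
\cL(\phi,\pi)=\big(d\phi+\sS\pi,\ d\pi+\phi\,U^*\Psi'\big)
\end{equation}
plus two further terms. These are the Lie derivative of $(U^*\vt,U^*\Psi)$ along $V$, and $(0,-U^*\vt\wedge U^*\iota_v\Psi')$. Evaluating $d\vt\wedge\Psi=0$ on two tangent vectors and two vectors of $\cN$ shows that $\operatorname{tr}\sS$ is a linear combination of $U^*\Psi$ and $d\,U^*\vt$. We write $\cC(\sS)$ for $\cC$ applied to the quadratic form $\pi\wedge\sS\pi$.

At an isometric immersion $R$, the operator $\cL$ is $\Omega\mapsto d(\Omega\times dR)$. Here $\phi$ and $\pi$ represent the normal and tangential parts of the rotation field $\Omega$. The characteristics of $\cL$ are the asymptotic curves. Where $K>0$, the elimination of $\pi$ leaves a scalar elliptic equation of second order for $\phi$.

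If $\sS$ is trace free, $\mathsf a$ is a 1-form and $b$ is a 2-form, then
\begin{equation}\label{class}
(\phi,\pi)\longmapsto\big(d\phi+\mathsf a\phi+\sS\pi,\ d\pi-\mathsf a\wedge\pi+b\phi\big)
\end{equation}
is the general Euler--Lagrange operator of $\pi\wedge d\phi$ plus a quadratic form in $(\phi,\pi)$. This class is preserved by the substitutions
\begin{equation}\label{sub}
(\phi,\pi)\longmapsto(a\phi,\ \pi/a+\phi\,\mathsf c),
\end{equation}
where $a$ is a nonvanishing function and $\mathsf c$ is a 1-form. They replace $\sS$ by $\sS/a^2$. At an immersion the Lagrangian is a constant multiple of $\det(\Omega,d\Omega,dR)$. So, up to a constant factor, the operators of affinely equivalent surfaces differ by such a substitution.

\medskip\noindent\emph{Thin surfaces.}
On the cylinder with coordinates $(\ta,Y)$, where $\rho=\rho(Y)$ and $\zeta=\zeta(Y)$, consider
\begin{equation}\label{thin}
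g=\ep^{-4}d\zeta^2+\ep^{-2}(d\rho^2+\rho^2d\ta^2+\gamma).
\end{equation}
For $\gamma=0$ this is the metric of the image of \eqref{rev} under $\operatorname{diag}(\ep^{-1},\ep^{-1},\ep^{-2})$. Take $\omega_1$ proportional to $d\zeta$. Let $X$ be the longitude of $N$, $\ep B$ its latitude, and $\ep C$ the angle from the northward direction to $e_1$. Then $(\ta,Y,X,B,C)$ are coordinates on $P$. The forms $\vt/\ep$ and $\ep\Psi$ are analytic in the 1-jet of $\gamma$ and in $\ep^2$, up to $\ep=0$. For $\ep=0$ and $\gamma=0$ they are
\[
\vt_0=dC-B\,dX-\rho_\zeta\,d\ta,\qquad
\Psi_0=d\zeta\wedge(dB+C\,dX)+\rho\,d\ta\wedge dX.
\]
We call this limit the \emph{model}. The passage to it is uniform in $Y$ if we use the variables $B/r$, $C/r$, $r^2\gamma$, $\ep^2r^2$ and the forms $\vt/(\ep r)$, $\ep r\Psi$. This is so because $\ep r$ is the reciprocal of the local radius.

For maps with $(X,Y)=(x,y)$, the model equations are
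\[
B=C_x-\rho_\zeta\ta_x,\qquad C_\zeta=\rho_\zeta\ta_\zeta,\qquad B_x+C+\rho\ta_\zeta=0.
\]
They are linear. In the frequencies $|k|\ge2$ they reduce to $\ta_{yy}+q\ta_{xx}=0$, and $\ta$ determines $B$ and $C$. Hence they have the solutions
\begin{equation}\label{sol}
\ta=x-\frac an\,\psi(y)\sin n(x-t),\qquad a,t\in\C,
\end{equation}
with $(B,C)=(-\rho_\zeta,0)$ when $a=0$.

Take $\cN=\ker\vt\cap\{dX=dY=0\}$. Then $\pi=\rho\dot\ta\,dx-\dot B\,d\zeta$ and $\sS\pi=-\dot B\,dx+\rho_{\zeta\zeta}\dot\ta\,d\zeta$. Write $\pi=\pi_1dx+\pi_2dy$ and make the substitution $(r\phi,\pi/r)$. Whatever $\ta,B,C$ may be, the operator \eqref{lin} becomes the operator $\cL_0$ of the form \eqref{class} with
\begin{equation}\label{L0}
\mathsf a=m\,dy,\qquad b=dy\wedge dx,\qquad \sS_0\pi=\pi_2\,dx-q\pi_1\,dy.
\end{equation}

The normal lines of the thin surfaces, pulled back to \eqref{rev}, converge to the horizontal radial lines. So the substitutions relating their operators converge as $\ep\to0$. It follows that the operator of \emph{every} affine image of \eqref{rev} is carried to a constant multiple of $\cL_0$ by an analytic substitution \eqref{sub}.

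\section{Solvability of the linearized equation near a belt}

Let $\nu>2$ be a half-integer. Let $w(y)\ge1$ be smooth, equal to $1$ near $[-y_0,y_0]$ and to $e^{\nu|y|}$ for large $|y|$. Let $\beta(y)$ be a cutoff with values in $[0,1]$ that equals $1$ near $[-y_0,y_0]$. For small real $\vs$ we evaluate Fourier series $\sum u_k(y)e^{ikx}$ on the \emph{cycle} $\im x=\vs\beta(y)$. We write $\|u\|_s$ for the $H^s$ norm of $wu$ on this cycle. Operators that act on each frequency separately do not depend on $\vs$. Products do not depend on it either, as long as $\vs$ ranges over an interval on which the norms are finite.

Let $\mathcal G$ be the span of the solutions of $\cL_0u=0$ that have a single frequency and satisfy $u/w\in L^2$. Their component $\pi_1$ solves $P_k\pi_1=0$. By Proposition \ref{gap}, $\mathcal G$ is spanned by all the solutions with $|k|<\nu$ and by those with $\pi_1=\psi e^{\pm inx}$. Choose 2-forms $\Theta_i$ of single frequency that are dual to a basis of $\mathcal G$ for the pairing $\int\phi\,\Theta$. They can be supported in any given interval of $y$ away from $\operatorname{supp}\beta$.

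\begin{prop}\label{belt}
Let $\cL$ be the sum of an operator \eqref{class} with $\sS=\sS_0$ and an operator $Q$ of order zero that vanishes on the belt. Let $|\cL|_s$ be the $C^s$ norm, on the cycle, of the coefficients of $\cL-\cL_0$. If $|\vs|$ and $|\cL|_d$ are small, there is a linear operator $f\mapsto(u,(b_i))$, holomorphic in the coefficients, such that $\cL u=f-(0,\sum b_i\Theta_i)$ and
\begin{equation}\label{tame}
\|u\|_s+\sum|b_i|\le C_s\big(\|f\|_{s+d}+|\cL|_{s+d}\|f\|_d\big).
\end{equation}
Its $j$th commutator with $\pa_x$ satisfies \eqref{tame} with $|\cL|_{s+d+j}$ in place of $|\cL|_{s+d}$, and with $C_s$ depending also on $j$ and $|\cL|_{d+j}$.
\end{prop}

\begin{proof}
Write $f=(f_1dx+f_2dy,\ f_3\,dy\wedge dx)$ and $D=(1-\pa_x^2)^{1/2}$. Put $[f]=\|D^2f_1\|_0+\|D^2f_2\|_0+\|Df_3\|_0$. Let $z$ be the minimum of $1$ and the distance to the belt. We first solve the equation for $\cL_0$, with the estimate
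\begin{equation}\label{basic}
\|D\phi\|_0+\|\pi\|_0+\|z^3D^3\phi\|_0+\|z^3D^2\pi\|_0\le C[f].
\end{equation}

Each frequency gives a system of ordinary differential equations with exponents $\pm k$ at infinity. It is Fredholm in the weighted space, and its cokernel is the corresponding part of $\mathcal G$. So only large $|k|$ need attention, say $k>0$. There $\pi_2=f_1-ik\phi$ and, with $f_4=f_3+ikf_1$,
\[
(k^2-1)\phi=\pi_1'-m\pi_1-f_4,\qquad -P_k\pi_1=(k^2-1)f_2+(\pa_y+m)f_4.
\]
Suppose first that $w=1$ and $\vs=0$. Use Proposition \ref{gap} and the identity $P_k^{-1}=(1+2k^2P_k^{-1})(P_k+2k^2)^{-1}$. They give $\|\pi_1\|+k^{-1}\|\pi_1'\|\le C[f]$. Multiplying the equation by $z^{2j}\bar\pi_1$ and using $q\ge cz$ outside the belt, we get
\[
\|z^j\pi_1'\|+k\|z^{j+1/2}\pi_1\|\le C\big(\|z^{j-1}\pi_1\|+k^{-1}[f]\big).
\]
The cases $j=1$ and $j=5/2$ give \eqref{basic}. Now restore the weight $we^{-k\vs\beta}$. Conjugation by it adds to $P_k$ a term bounded by $C(|\vs|+1/k)(k|\pi_1'|+k^2|\pi_1|)$ and supported where $z\ge c$. This term is absorbed when $|\vs|$ is small and $k$ is large.

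For general $\cL$, write $\mathsf a=a_1dx+(m+a_2)dy$. From the solution $(\phi,\pi)$ just found, define
\[
\hat\phi=\phi-D^{-2}(a_2\pi_1),\qquad \hat\pi_1=\pi_1,\qquad \hat\pi_2=f_1-\hat\phi_x-a_1\hat\phi.
\]
Leave $Q$ aside for the moment. The first equation holds exactly. In the third, $(\pa_x-a_1)(\pa_x+a_1)-\pa_x^2$ has order zero. The term $-a_2\pi_1$ combines with $\pa_x^2(\hat\phi-\phi)$ to give $-D^{-2}(a_2\pi_1)$. In the second equation we substitute for $\pa_y\pi_1$ from the third. The only term that is not obviously two derivatives smoother than $\pi_1$ is then
\[
a_2\phi+D^{-2}(a_2\phi_{xx})=D^{-2}\big((a_2-\pa_x^2a_2)\phi-2(\pa_xa_2)\phi_x\big).
\]
Finally, the coefficients of $Q$ and their first two $x$-derivatives are $O(z^3|\cL|_d)$. By \eqref{basic}, the total error $Ef$ satisfies $[Ef]\le C|\cL|_d[f]$. Replacing $f$ by $(1+E)^{-1}f$ gives the solution.

A commutator of $E$ with $\pa_x$ is obtained by differentiating the coefficients. The Leibniz formula for $(1+E)^{-1}$ and interpolation therefore give \eqref{tame} for the derivatives in $x$, and the statement on commutators. After the elimination of $\pi_2$, the equation is a first order system for $(\phi,\phi_x,\pi_1)$, solved for the $y$-derivatives. This gives the remaining derivatives by induction.
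\end{proof}

\section{A surface with handles and one convex end}

Let a handlebody in $\R^3$ be given. Choose a polygonal spine whose vertices have degree at most three and whose angles are obtuse. Attach to it an arc that ends vertically above everything else. Replace the edges by fine, slightly zigzag paths. We can then assume that all edges have the same length, that no two edges at a vertex are collinear, and that nonadjacent vertices are farther apart than adjacent ones by a definite factor.

Take a neighborhood of the belt of \eqref{rev} with $n=10$. Rescale it along and across its axis, so that at each of its two ends it is tangent to a unit sphere along a very small circle. Smooth the profile at the two junctions, keeping it strictly concave there. We call this piece a \emph{neck}. After scaling the graph, put a unit sphere at each vertex and a neck on each edge. The resulting surface is isotopic to the boundary of the handlebody. On each sphere, the point opposite to any of its necks belongs to the surface.

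Apply a linear map $T$ close to the identity, such that the form $(T^tT)^{-1}$ is not a multiple of the Euclidean form on any plane orthogonal to the axis of a neck. Then keep only a lower cap of the top ellipsoid. Continue this cap upward as a graph of positive curvature that is eventually a paraboloid of revolution. Rescale so that the curvature at the vertex of that paraboloid is $1$. The result is a complete embedded surface $H$.

On the end of $H$ let $\varrho$ be the distance to the axis. There we use the coordinates $(x,y)$ with $y=-\log\varrho$, the unknowns $(\varrho\phi,\pi/\varrho)$, and Sobolev norms with the weight $\varrho^{-\nu}$. The operator $\cL_H$ of $H$ then tends to $\cL_0$ with $q=m=1$.

For $u=(\phi,\pi)$, with rotation field $\Omega$, let $\ell_i(u)$ be $\ell$ applied to the variation of $\cC(\sS)$ on the $i$th belt. Choose compactly supported closed 1-forms $\lambda_j$ that give a basis of $H^1_c(H)$ and are constant multiples of $dx$ near each belt. Let $\Lambda u$ be the list of the $\ell_i(u)$ and of the periods $\int\lambda_j\wedge(\Omega\times dR)$.

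\begin{prop}\label{head}
If $\nu$ is large enough, the pairs $(\cL_Hu,\Lambda u)$ with $u\in C_c^\infty$ are dense in the product of the weighted space $H^s$ with the target space of $\Lambda$, for every $s\ge d$.
\end{prop}

\begin{proof}
\emph{Step 1: a parametrix.} Cover $H$ by neighborhoods of the belts, by small discs on which $K>0$, and by the end. On each of these sets $\cL_H$ has a right inverse $\cR_i$. Near a belt it is given by Proposition \ref{belt}, with the $\Theta_i$ supported outside the neighborhood. On a disc it is given by the Dirichlet problem. On the end it is given by the Fourier transform and a Neumann series, since $\nu\notin\Z$.

Put $\cP=\sum\chi_i'\cR_i\chi_i$. Here $(\chi_i)$ is a partition of unity, $\chi_i'=1$ near $\operatorname{supp}\chi_i$, and all the cutoffs are constant near the belts. Near $\operatorname{supp}d\chi_i'$, the function $\cR_i\chi_if$ solves a homogeneous elliptic equation. So $\cL_H\cP-1$ is smoothing, and its values are supported in a fixed compact set.

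It follows that the annihilator of our set of pairs is finite dimensional and independent of $s$. It decreases as $\nu$ increases. It therefore suffices to show that an element which belongs to it for all $\nu$ is zero.

Such an element consists of an $\R^3$-valued distribution $G$, vectors $p_j$ and numbers $c_i$. With $\Gamma=dG+\sum p_j\lambda_j$, they satisfy
\begin{equation}\label{adj}
\int\Gamma\wedge(\Omega\times dR)+\sum c_i\ell_i(\Omega)=0\qquad\text{for all }\Omega\in C_c^\infty .
\end{equation}
Outside the belts, the local primitives of $\Gamma$ solve $\cL_HG=0$. On the end, each Fourier coefficient of $G$ solves an ordinary differential equation with bounded coefficients and decays faster than every exponential. So $G=0$ there. By unique continuation, $\Gamma$ vanishes on any component of $\{K>0\}$ in which it vanishes on an open set.

\emph{Step 2: the response of a neck.} We work in the coordinates used before applying $T$. Consider the surface of revolution formed by the $i$th neck and one of its two spheres, without the other necks. Let $f(z)$ be its profile. Let $\Omega$ be a solution of frequency $|k|\ge2$ near the neck, and $W$ its bending field, so that $dW=\Omega\times dR$. The corresponding infinitesimal bending of $H$ is, in these coordinates, the displacement $(T^tT)^{-1}W$. Since $\ell$ is invariant under rotations, only the rotational average of this displacement contributes to $\ell_i(\Omega)$. Hence $\ell_i(\Omega)=0$ if $|k|>2$.

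For $|k|=2$, the radial and angular components of $W$ are $-2v\cos2x$ and $v\sin2x$, where $fv''+3f''v=0$. Choose the origin of $x$ so that the horizontal trace free part of $(T^tT)^{-1}$ is $c\operatorname{diag}(1,-1)$. By the choice of $T$, $c\ne0$. The averaged displacement changes the profile by $\dot f=-3cv/2$. So it changes $f''/f$ by $6cf''v/f^2$. The asymptotic directions are $dx^2=(f''/f)\,dz^2$. Therefore $\ell_i(\Omega)$ is a nonzero multiple of
\begin{equation}\label{resp}
\int_{f''>0}\sqrt{f''/f}\;\frac vf\,dz .
\end{equation}

Take the solution that is regular at the pole of the sphere. Extend the coordinate $y$ of the neck by requiring $dy$ to be proportional to $dz/f^2$. Then $(v/f)_{yy}=4\tilde q\,v/f$, where $\tilde q=q$ on the belt and $\tilde q>0$ beyond it. Also $v/f\to0$ at the pole. So we may assume that $v/f$ is positive and increasing as it enters the belt. It stays positive across the belt, because $q>-1$ and $2y_0<2/5$. Thus \eqref{resp} is not zero.

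\emph{Step 3: crossing a neck.} Suppose that $\Gamma=0$ on one side of the $i$th belt, and that the other side leads to a sphere. Near the neck write $\Gamma=dG'$, with $G'=0$ on the first side. Insert in \eqref{adj} a solution $\Omega$ multiplied by a cutoff. We obtain
\begin{equation}\label{green}
\oint G'\cdot(\Omega\times dR)=\pm c_i\ell_i(\Omega),
\end{equation}
where the integral is over a parallel on the second side. This Wronskian pairs the solutions of frequencies $k$ and $-k$ nondegenerately. By Step 2, $G'$ has only the frequencies $|k|\le2$ on the second side. It therefore continues, as a solution, to the whole sphere minus the pole.

By unique continuation, the differential of this solution is $\Gamma$ outside the other necks. Since the pole lies on $H$, the solution is regular there. Its Wronskian with the regular solution of Step 2 then vanishes, by Stokes' theorem. So $c_i=0$. The Fourier coefficients of $G'$ now solve homogeneous ordinary differential equations across the belt, and they vanish.

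Starting from the end and crossing the necks in turn, we find that all the $c_i$ vanish and that $\Gamma=0$. As $G$ has compact support, the $p_j$ vanish and $G=0$.
\end{proof}

The proposition also holds for the paraboloid $H'$, which has no necks. Fix a $\nu$ that serves for both. From now on, except on the necks, $n$ is a fixed integer larger than $2\nu+2$.

\section{Reduction to finitely many obstructions}

\noindent\emph{The closed surface.}
Let $L$ be large and $\ep=e^{-L}$. In the thin surface of revolution of Section 2, use a cutoff to replace $r$ by $r_\infty e^{|y|}$ for $|y|\ge L/2+1$. Its two ends are then paraboloids with curvature $1$ at their vertices. Replace one tip by a translate of $H$. Call the resulting smooth closed surface $M$, and its metric $g_*$.

For a fixed large $L_0$, $M$ consists of the \emph{cylinder} $|y|\le L-L_0$ and of two \emph{heads}, which are fixed compact parts of $H$ and $H'$. The belt of the cylinder is the \emph{main belt}. The \emph{analytic zone} is the union of $\{|y|<L/2-1\}$ and of small neighborhoods of the belts of the necks.

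The metric $g_*$ is a limit of analytic metrics. Indeed, choose a smooth defining function of $M$, of polynomial growth. We can take it analytic near the belts of the necks, and equal to $x_1^2+x_2^2$ minus a function of $x_3$ in the horizontal slab containing $|y|\le L/2$. Its convolutions with narrow Gaussians are entire and converge to it in $C^\infty_{\rm loc}$. Shifting the contour shows that they also converge on a fixed complex neighborhood of the analytic zone. For large $L$ this neighborhood includes $|\im\ta|\le1$ on the cylinder, since the distance to the boundary of the slab is at least of the order of the square of the radius. We project $M$ onto the zero set along a transversal field that is analytic in the analytic zone. This gives an embedding $\iota$ with analytic image, as close to the inclusion as we wish. We give $M$ the analytic structure of $\iota(M)$ and denote the induced metric by $g_0$.

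\medskip\noindent\emph{Unknowns and norms.}
For $g$ near $g_*$, identify $(TM,g)$ with $(TM,g_*)$ by an isometry that is a pointwise analytic function of $g$, as in Section 2 on the cylinder. Then $P$ is fixed, and $\vt$, $\Psi$ depend on the 1-jet of $g$. Maps $U$ are regarded as sections of a vector bundle. For this we use the coordinates $(\ta,Y,X,B/r,C/r)$ on the cylinder, and on the heads a fixed chart compatible with the projection. These sections may be complex, but we require $A$ to be the identity outside the analytic zone.

The forms are normalized as in Section 2. Norms are taken as in Section 3, with the weight $w$ extended to the heads by a constant. Near every belt we use the cycle $\im x=\vs\beta(y)$, with $\beta$ supported in the analytic zone.

We take $\cN=\ker\vt\cap\{dY=0,\ \chi\,dX+(1-\chi)d\ta=0\}$, where $\chi(y)$ passes from $1$ to $0$ at $|y|=L/3$. Beyond this, and on the heads, $\cN$ is tangent to the fibers. Let $U_a$ be the section given by the inclusion of $M$, plus the terms of frequency $n$ of the solution \eqref{sol}, cut off at $|y|=L/4$.

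Let $\chi_0(y)\ge0$ be a bump function, supported away from $\operatorname{supp}\beta$ in a region where $y>0$ and $r'>0$. Put
\[
(\Theta_0,\Theta_1,\Theta_2,\Theta_3)=\chi_0\,\big(\cos n(x-t),\ \cos x,\ \sin x,\ 1\big)\,dy\wedge dx .
\]
We introduce auxiliary unknowns, namely a constant $\kappa_0$ and functions $\kappa_1,\kappa_2,\kappa_3$ of $t$. Our equation is $\cF(U,\kappa,g)=0$, where
\begin{equation}\label{F}
\cF=\Big(U^*\vt,\quad U^*\Psi-\sum_{i=0}^3\kappa_i\Theta_i,\quad \cC(\sS)\ \text{on each belt},\quad \int\lambda_j\wedge U^*\mathbf w\Big).
\end{equation}

Fix a small $\sigma>0$. The parameters range over
\[
\cW_\tau=\big\{(\vs,t):\ t\in\C/\tfrac{2\pi}n\Z,\quad |\vs-\sigma\im t|<\sigma(\tau-|\im t|)\big\}.
\]
All our functions are holomorphic in $t$ and have Fourier coefficients independent of $\vs$. The metric does not depend on $t$. We write $|\cdot|_s$ for the supremum over $\cW_\tau$ of the weighted $H^s$ norm. For a variation of the metric, the derivatives are evaluated at the points $A$. Since $w\ge1$, the usual estimates for products and compositions hold uniformly in $L$.

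Put $y_1=y_0/2$ and define $\tau_0>0$ by
\begin{equation}\label{tau}
\tfrac12\psi(y_1)\cosh\big(n(1-\sigma)\tau_0\big)=1 .
\end{equation}
We say that $(U,\kappa,g)$ is \emph{$\delta$-close} on $\cW_\tau$ if $L>1/\delta$, $|\tau-\tau_0|<\delta$, and $U-U_{1/2}$, $\kappa$, $g-g_*$ are smaller than $\delta$ together with their derivatives of order at most $d$, including those in $t$. Until the end of Section 6, $o(1)$ refers to $\delta\to0$. Constants do not depend on $L$ or $\iota$.

\medskip\noindent\emph{The obstructions.}
The elements of $\mathcal G$ that annihilate $\Theta_1,\Theta_2,\Theta_3$ have a basis $G_1,\dots,G_{p-1}$, whose components $\pi_1$ are
\begin{equation}\label{rows}
y+c,\qquad re^{\pm ix},\qquad v(y)e^{ikx}\quad(2\le|k|<\nu,\ P_kv=0),\qquad \psi e^{\pm inx}.
\end{equation}
Here $c$ is a constant and $v$ runs over two independent solutions. The three omitted elements are the rotations, for which $\pi_1=1$, or $\pi_1=0$ and $\phi=e^{\pm ix}/r$. For $F$ in the target of $\cF$, let $\cO^0_i(F)$, $i<p$, be the pairing of its first two components with $G_i$. Let $\cO^0_p(F)$ be $\ell$ applied to its third component on the main belt.

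\begin{prop}\label{red}
Let $(U,\kappa,g)$ be $\delta$-close, with $\delta$ small. There are linear operators $F\mapsto(\dot U,\dot\kappa_1,\dot\kappa_2,\dot\kappa_3)$ and $F\mapsto\cO(F)\in\C^p$, holomorphic in $t$ and independent of $\vs$, with the following properties.
\begin{enumerate}
\item $|\dot U|_s+|\dot\kappa|+|\cO(F)|\le C_s\big(|F|_{s+d}+(|U-U_{1/2}|_{s+d}+|g-g_*|_{s+d})|F|_d\big)$.
\item If $\cO(F)=0$, then $|\cF'(\dot U,\dot\kappa,0)-F|_0\le C|\cF|_d|\dot U|_d$.
\item The functional $\cO-\cO^0$ and its derivative in $t$ have norm $o(1)$ on $H^d$. Near the circle $y=y_1$ they are given by functions that are $o(1)$ in $C^j$. Here $j$ is arbitrary, provided $d$ is chosen accordingly.
\end{enumerate}
\end{prop}

\begin{proof}
Near each belt, remove from $\sS$ its trace and an extension of $\cC(\sS)$, using a linear extension operator in $y$. This changes $\cL$ by terms that are linear in $\cF$. After a substitution \eqref{sub}, the new operator has the form required by Proposition \ref{belt}. This holds near each neck, and on the whole cylinder if $L_0$ is large. Outside these sets we continue it by $\cL_0$, with a cutoff. On the cylinder we use $\Theta_1,\Theta_2,\Theta_3$ and forms dual to the $G_i$.

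Form $\cP=\sum\chi_i'\cR_i\chi_i$ as in Proposition \ref{head}, with the cylinder in place of the end. We take all the cutoffs constant on the supports of the functions $\beta$. Let $\Lambda$ now denote the linearized periods and the functionals $\ell_i$ at $U$. Apart from the multiples of the $\Theta_i$, we have
\[
(\cL,\Lambda)\cP f=(f,c)+\cK(f,c),
\]
where the last component of $\cK(f,c)$ is $\Lambda\cP f-c$. By interior elliptic estimates, $\cK$ maps $H^d$ to every $H^s$, with norm at most $C_s(1+|\cL|_{s+d})$. Its values are supported in fixed compact parts of $H$ and $H'$, on which the cycle is real. After division by the weight, the image of the unit ball therefore lies in a fixed compact set.

By Proposition \ref{head} there is a fixed operator $\cR_0$ of finite rank, with values in $C_c^\infty$, such that
\[
\cK'=\big(1-(\cL,\Lambda)\cR_0\big)\cK
\]
has norm at most $1/2$ on $H^d$. We can take the values of $\cR_0$ to be trigonometric polynomials in $x$ near the belts. The bound then holds on all our cycles if $\sigma$ and $\delta$ are small. The operator
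\begin{equation}\label{inv}
(\cP-\cR_0\cK)(1+\cK')^{-1}
\end{equation}
is a right inverse of $(\cL,\Lambda)$ modulo the $\Theta_i$. It satisfies \eqref{tame}, because $\cK'$ is smoothing. Let $u=(\phi,\pi)$ be the solution that it gives for the data determined by $F$. The coefficients of the $\Theta_i$ define $\dot\kappa_1,\dot\kappa_2,\dot\kappa_3$ and $\cO_1,\dots,\cO_{p-1}$.

Under the variation \eqref{var}, $\cC(\sS)$ varies by $\cD V+\cM u$, up to terms bilinear in $\cC(\sS)$ and $V$. Here $\cM$ is a first order operator. On each belt we solve $\cD V=F_3-\cM u$ by Proposition \ref{conf}, where $F_3$ is the third component of $F$. We extend $V$ with support in the analytic zone. On the necks the solvability condition has been imposed through $\Lambda$. On the main belt we put $\cO_p=\ell(F_3-\cM u)$, and first subtract a multiple of $(0,1)$ from the right side. This proves 1. Every term we have neglected is bilinear in $\cF$ and $\dot U$; for the periods this follows from \eqref{str}. So 2 holds.

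For 3, pair the equation for $u$ with $G_i$, cut off at $|y|=L/2$. In this region $\cL-\cL_0=o(1)$, and $G_i/w$ decays exponentially. Hence $\cO_i-\cO_i^0=o(1)$ for $i<p$. The same is true for $i=p$, because $\cM=0$ in the model.

It remains to bound the derivatives of the kernel of $\cO$; interpolation then gives their smallness. Let $F$ be supported in the open main belt. By the last assertion of Proposition \ref{belt}, the local solution for $\pa_x^jF$ is a sum of $x$-derivatives of functions that are bounded in terms of a fixed Sobolev norm of $F$. Interior estimates still apply to $\cK$, and in $\ell(\cM u)$ we integrate by parts in $x$. Thus $\cO(\pa_x^jF)$ is bounded by a Sobolev norm of $F$ whose order does not depend on $j$.

To obtain the same for derivatives in $y$, we precede \eqref{inv} by a local step, applied to the part of $F$ near $y=y_1$. Eliminate $\pi_2$, integrate the right sides of the other two equations in $y$, and cut off inside the belt. The remainder has one more derivative in $y$ and a bounded number fewer in $x$. We repeat this $j$ times and apply \eqref{inv} to what is left. The local step contributes a functional with a smooth kernel to $\cO_p$. So the derivatives of order at most $j$ of the kernel of $\cO$ are bounded in a fixed negative Sobolev space near $y=y_1$, which suffices. Finally, all these constructions are bounded holomorphic functions of the coefficients. By Cauchy's estimates their derivatives in $t$ obey the same bounds.
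\end{proof}

\section{Removal of the obstructions by changes of the metric}

On $M$ consider the analytic functions $Z=\ep(x_1+ix_2)\circ\iota$, $\bar Z=\ep(x_1-ix_2)\circ\iota$ and $\zeta=\ep^2x_3\circ\iota$. In the model $Z=\rho e^{i\ta}$. We use variations of the metric of the form
\begin{equation}\label{ctrl}
\dot g=\ep^{-2}(Z\bar Z)^n\big(2\varphi\,d\zeta^2+\varphi_1\,d\ta\,d\zeta+\varphi_2\,d\ta^2\big),
\end{equation}
where $2i\,d\ta=dZ/Z-d\bar Z/\bar Z$ and the coefficients are holomorphic functions of $(Z,\bar Z,\zeta)\in\C^3$. These tensors are analytic on all of $M$. The factor $(Z\bar Z)^n$ makes their weighted norms bounded in terms of the coefficients, uniformly in $L$. Let $K_\tau\subset\C^3$ be the set of values of $(Z,\bar Z,\zeta)\circ A$ on the cycles, for $(\vs,t)\in\cW_\tau$.

\begin{prop}\label{control}
Let $(U,\kappa,g)$ be $\delta$-close on $\cW_{\tau+\mu}$, with $\delta$ small and $0<\mu<\delta$. Let $G$ be a bounded holomorphic $\C^p$-valued function of period $2\pi/n$ on $|\im t|<\tau+\mu$. Then there are a constant $\dot\kappa_0$ and a tensor \eqref{ctrl}, independent of $t$, such that
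\[
\cO\big(\cF'(0,\dot\kappa_0,\dot g)\big)=G\qquad\text{for }|\im t|<\tau .
\]
The coefficients of $\dot g$ are holomorphic on the $c\mu$-neighborhood of $K_{\tau-\mu}$ and on a fixed neighborhood of the real surface. They are bounded there, as is $\dot\kappa_0$, by $C\mu^{-d}\sup|G|$.
\end{prop}

\begin{proof}
Apply $1+\pa_t$, which is invertible on periodic functions, to the first $p-1$ equations. Call the resulting left side $\cA(\dot\kappa_0,\dot g)$. All its components are now of second order in $\dot g$. We invert $\cA$ in the Hardy space of the annulus $|\im t|<\tau$, treating high and low frequencies in $t$ separately.

In the model, the variation $\gamma=2v\,d\zeta^2$ leaves $\Psi_0$ unchanged and adds $\rho v_\ta\,dY$ to $\vt_0$. So it replaces $q$ by $q-\rho^2v_{\ta\ta}$ in $\sS_0$. Let $E_1,\dots,E_{p-1}$ be the functions \eqref{rows}. Let $E_p=|q|^{-1/2}$ on the belt and $E_p=0$ elsewhere. Up to signs, the model obstructions produced by $\varphi$ are
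\begin{equation}\label{mod}
\int\rho^{2n+2}E_i\,\varphi_\ta\,dx\,dy\quad(i<p),\qquad
\int\rho^{2n+2}E_p\,\varphi_{\ta\ta}\,dx\,dy,
\end{equation}
where $\varphi$ is evaluated at $(\ta(x,y,t),y)$, with $\ta$ given by \eqref{sol} and $a=1/2$.

\emph{Step 1: folds and peak functions.} For $s\in\T$ put $t_s=s-i\tau$. The corresponding cycle is $\im x=-\sigma\tau$ near the main belt. Let $J$ be the Jacobian of $A$. In the model $J=1-\frac12\psi\cos n(x-t)$. By \eqref{tau}, for $\tau=\tau_0$ it vanishes at $(s-i\sigma\tau,y_1)$. At this point $J_x$ is imaginary, $J_y$ is real, and neither is zero. Hence in general $J(\cdot,t_s)$ has a nearby zero $z_s$ on the cycle, depending regularly on $s$. As $t$ is defined modulo $2\pi/n$, each boundary value of $t$ has $n$ such points.

In the model, the maximum of $\log|Z|$ over $\re x$ is
\[
\log\rho-\vs\beta+\frac{\psi}{2n}\sinh\big(n|\vs\beta-\im t|\big).
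\]
This is a convex function of $(\vs,\im t)$ on the parallelogram that defines $\cW_\tau$. For $y$ near $y_1$ it is strictly larger at the vertex $(-\sigma\tau,-\tau)$ than at the other three. So it decreases at least linearly away from that vertex. Choose a real quadratic polynomial $Q(\zeta)$ with the right slope at $\zeta(y_1)$ and a large leading coefficient. Then $|Ze^{-Q}|$ attains its maximum only at the points $(z_s,t_s)$, nondegenerately in $\re(x-t)$ and $y$. Put $h_s=1-c_sZe^{-Q}$, with $c_s$ such that $h_s\circ A=0$ at $(z_s,t_s)$. Since $\ta_t=1$ where $J=0$, the differential of $h_s\circ A$ at this point is $-i\,dt$.

In general, $A$ has rank two as a function of $(x,y,t)$, and rank one in $(x,y)$, at $(z_s,t_s)$. So we can add to $h_s$ a small affine function of $(Z,\zeta)$ to obtain again
\begin{equation}\label{peak0}
h_s\circ A=0,\qquad d(h_s\circ A)=-i\,dt\qquad\text{at }(z_s,t_s).
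\end{equation}
The real part of the Hessian in the real directions stays positive definite, and $|\vs+\sigma\tau|\le2\sigma(\im t+\tau)$. Hence on all the cycles
\begin{equation}\label{peak}
\re h_s\circ A\ge c\min\big(1,\ |(x,y)-z_s|^2+|\re t-s|^2+\im t+\tau\big),
\end{equation}
where $\re t-s$ is taken modulo $2\pi/n$. On the heads $h_s$ is close to $1$.

\emph{Step 2: differentiation along the folds.} We work with Taylor series at $(z_s,t_s)$, up to a large fixed order. The surface $J=0$ is parametrized by $(y,t)$. The map $A$ restricted to it is invertible, since in the model it has the form $(t+\ta_c(y),y)$. Let $V_s$ be the image of $\pa_y$ under this map, truncated to a polynomial vector field in $(Z,\zeta)$.

Where $J=0$, $V_s\circ A$ lies in the range of $d_{x,y}A$. So the numerators in Cramer's rule are divisible by $J$. Therefore, to the chosen order, $V_s$ lifts through $A$ to a regular vector field in $(x,y)$. In the model $V_s=\pa_Y+\ta_c'(Y)\pa_\ta$ commutes with $\pa_\ta$, and its lift is tangent to the curve $J=0$.

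In the model, consider the restrictions of $E_1,\dots,E_p$ to the union of the $n$ germs of the complex curve $J=0$ at the points $z_s$ belonging to a given $t$. We claim that they are linearly independent. Translation of $x$ by $2\pi/n$ separates the frequencies $|k|<\nu$, because $n>2\nu$. For each $k\ne0$ the independence is clear. The remaining functions restrict to a basis of the span of
\[
y+c,\qquad 1,\qquad \sqrt{4-\psi^2},\qquad |q|^{-1/2}.
\]
These are independent: the last is singular at $y_0$, the first is unbounded, and the third is not constant. So, for some $j_0$, the matrix of the derivatives of order at most $j_0$ of the $E_i$ along these curves has rank $p$. By translation invariance, $j_0$ does not depend on $t$.

\emph{Step 3: high frequencies.} For $l\in n\mathbb N$ and $v\in\C^p$ consider the entire function
\begin{equation}\label{beam}
\varphi=l^{-1/2}\sum_{j\le j_0}\int_0^{2\pi}e^{ils}\,\big(b_j(s)\cdot v\big)\,V_s^j\big(e^{-lh_s}\big)\,ds,
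\end{equation}
where the smooth functions $b_j:\T\to\C^p$ are still to be chosen. By \eqref{peak}, $\cA\varphi=O(e^{-cl})$ on the circle $\im t=\tau$. On the circle $\im t=-\tau$, up to the same error, only small neighborhoods of the $n$ points $(z_s,s)$ with $t_s=t$ contribute. There $\cO$ has a regular kernel, by Proposition \ref{red}. We use the lift of Step 2 to integrate $V_s^j$ by parts. The truncation errors vanish to high order at $(z_s,s)$, and they contribute $O(1/l)$.

The remaining integrals, over $(x,y,s)$, have the phase $h_s\circ A-i(s-\re t)$. Differentiating the first identity of \eqref{peak0} in $s$ gives $\pa_sh_s=i$. So the phase and its differential vanish at the $n$ points. By \eqref{peak} its real part has a nondegenerate minimum there. The method of stationary phase \cite[Theorem 7.7.5]{Ho} gives
\begin{equation}\label{symb}
\cA\varphi=e^{il\re t}\big(\mathsf m(t)+O(1/l)\big)v\qquad(\im t=-\tau),
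\end{equation}
with a matrix $\mathsf m(t)$ that is linear in the values $b_j(s)$ at these points.

By \eqref{mod}, in the model the vectors that multiply the $b_j(s)$ are the columns of the matrix of Step 2, up to an invertible triangular transformation in $j$. Let the $b_j$ be given by the right inverse of least norm of the resulting matrix. They are smooth, and $\mathsf m=1$ in the model. By part 3 of Proposition \ref{red}, $\mathsf m=1+o(1)$ in general.

The errors $O(1/l)$ with $l>l_0$ form an operator on $L^2$ with Hilbert--Schmidt norm $O(l_0^{-1/2})$. Negative frequencies are treated in the same way on the other circle, using $\bar Z$. For a fixed large $l_0$, we thus have a right inverse of $\cA$ on the frequencies $|l|>l_0$ of the Hardy space, with an error of norm less than $1/4$.

\emph{Step 4: low frequencies.} We show that in the model every trigonometric polynomial $G$ is obtained from some $\dot\kappa_0$ and a polynomial tensor \eqref{ctrl}. For integers $l,k$ with $j=ln-k\ne0$ we have
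\[
\int_0^{2\pi}e^{ij\ta+ikx}\,dx=2\pi e^{ilnt}J_l\big(j\psi/(2n)\big),
\]
where $J_l$ is the Bessel function. Take for $\varphi$ the product of $\rho^{|j|}e^{ij\ta}$ with a polynomial in $\zeta$. If $0<|k|<\nu$, only the obstructions of frequency $k$ are affected. Their weights in \eqref{mod} are linearly independent functions of $y$. By Weierstrass' theorem these obstructions can be made arbitrary multiples of $e^{ilnt}$.

For the four remaining obstructions use the basis $\psi e^{\pm in(x-t)}$ in place of $\psi e^{\pm inx}$. For $k=0$ and $l\ne0$ the weights are, up to a common factor,
\[
(y+c)J_l,\qquad \psi J_{l-1},\qquad \psi J_{l+1},\qquad E_pJ_l,
\]
with argument $l\psi/2$. The first three decay at different rates and the last has compact support. So they too are independent.

It remains to produce constant values of these four obstructions. The coefficient $\dot\kappa_0$ affects only the one attached to $\psi\cos n(x-t)$. It does so nontrivially, because the component $\phi$ of that solution is $(\psi'-m\psi)\cos n(x-t)/(n^2-1)$.

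A coefficient $\varphi_1(\zeta)$ is the variation of the metric under a twist $\ta\mapsto\ta+h(\zeta)$. The linearized equation is then solved by $\dot\ta=-h$. This affects only the obstruction attached to $y+c$, by a nonzero multiple of $\int dh$.

A coefficient $\varphi_2(\zeta)$ amounts to a variation $\dot\rho$ of the profile. Put $e=\rho_{\zeta\zeta}/\rho$. The model equation for $v=\rho(\ta-x)$ is $v_{\zeta\zeta}=e(v+v_{xx})$. So the obstruction attached to $\psi\sin n(x-t)$ and the obstruction $\cO^0_p$ are nonzero multiples of
\[
\int\dot e\,\rho^2\psi^2\,d\zeta\quad\text{and}\quad\int_{e>0}\dot e\,e^{-1/2}\,d\zeta,\qquad\text{where }\ \dot e=\frac{\dot\rho_{\zeta\zeta}-e\dot\rho}{\rho}.
\]
If a combination of these vanishes for all $\dot\rho$, then its weight, divided by $\rho$, solves $v_{\zeta\zeta}=ev$. It is thus a combination of $\rho$ and $\rho y$. The second weight is singular and $\psi^2$ is not affine in $y$, so the combination is trivial.

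Only finitely many polynomials are needed for $|l|\le l_0$. By Proposition \ref{red}, they serve for $\cA$ with an error $o(1)$.

\emph{Step 5: conclusion.} Steps 3 and 4 give a right inverse of $\cA$ with an error of norm less than $1/2$. A Neumann series removes the error. The Hardy norm of the right side is at most $C\mu^{-1}\sup|G|$. By \eqref{peak}, the function \eqref{beam} is $O(l^{j_0}e^{-cl\mu}|v|)$ on the $c\mu$-neighborhood of $K_{\tau-\mu}$. It is $O(e^{-cl}|v|)$ near the real surface. Summing over $l$ gives the stated bounds.
\end{proof}

\section{Main Results}

\begin{theo}\label{main}
Let $S$ be the boundary of a smoothly embedded handlebody in $\R^3$, of any genus. There are a real analytic closed surface $M$ and a real analytic map $(p,t)\mapsto R_t(p)$ from $M\times\R$ to $\R^3$, periodic in $t$, such that:
\begin{enumerate}
\item every $R_t$ is an embedding whose image is isotopic to $S$;
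\item the first fundamental form $dR_t\cdot dR_t$ does not depend on $t$; and
\item the volume enclosed by $R_t(M)$ is not constant.
\end{enumerate}
\end{theo}

\begin{rem}
The total mean curvature is constant along every smooth bending \cite{AR}, and the volume is constant for polyhedra \cite{Sa}. Theorem \ref{main} shows that the second fact has no analytic counterpart in any genus. Our surfaces are long and thin, and by \cite{Al} they are not tight. We do not treat embedded surfaces that bound no handlebody.
\end{rem}

The following consequence is immediate, so we give it first.

\begin{theo}
Every closed orientable surface has a real analytic metric with a continuous family of real analytic isometric embeddings in $\R^3$ whose images are pairwise noncongruent.
\end{theo}

\begin{proof}
The volume in Theorem \ref{main} is a nonconstant analytic function of $t$. Restrict $t$ to an interval on which it is strictly monotone.
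\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Fix $\delta$ so small that Propositions \ref{red} and \ref{control} apply. Let $a(t)=\frac12+a_1\cos nt$, with $a_1>0$ so small that $U^0=U_{a(t)}$ is well within the $\delta$-close range. We start from $(U^0,0,g_0)$. The function \eqref{sol} solves the model equations for every value of $a$, and $\psi$ decays like $e^{-n|y|}$ with $n>\nu+2$. Hence $|\cF(U^0,0,g_0)|_0$ is as small as we wish if $L$ is large and then $\iota$ is close to the inclusion.

\emph{The iteration.} Let $S_N$ be smoothing operators with
\[
|S_Nu|_{s+j}\le CN^j|u|_s,\qquad |u-S_Nu|_d\le CN^{-b}|u|_{d+b},\qquad b=200d.
\]
On the cylinder and near the belts we truncate smoothly to the frequencies $|k|\le N$, and convolve in $y$ with a kernel supported in $|y|\le1/N$ that has enough vanishing moments. This respects the weights $we^{-k\vs\beta}$ and the condition on the support of $A-\mathrm{id}$. Put $N_{j+1}=N_j^{4/3}$, $\mu_j=2^{-j}\delta/10$ and $\tau_{j+1}=\tau_j-3\mu_j$.

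Suppose that $(U^j,\kappa^j,g_j)$ is $\delta$-close on $\cW_{\tau_j}$, with error $\cF_j$. Proposition \ref{control} gives $(\dot\kappa_0,\dot g)$ such that $F=-\cF_j-\cF'(0,\dot\kappa_0,\dot g)$ has no obstruction. Proposition \ref{red} then gives $\dot U$ and the other $\dot\kappa_i$, on $\cW_{\tau_j-2\mu_j}$. Averaging with the complex conjugate solution, we make these corrections real for real $t$. We add $(S_{N_j}\dot U,\dot\kappa,\dot g)$ to the unknowns.

We claim that $|\cF_j|_0\le N_j^{-b}$ for all $j$, if $N_0$ is large and this holds for $j=0$. Note that $\mu_j^{-s}\le C_sN_j$ for every $s$. Let $M_{j,s}=1+|U^j-U^0|_s+|g_j-g_*|_s$. The two propositions give $M_{j+1,s}\le C_sN_j^{4d}M_{j,s}$ for large $s$, after a last increase of $d$. Hence $M_{j,s}\le C_s'N_j^{13d}$ for every $s$. Interpolating between this bound and the induction hypothesis gives $|\cF_j|_s\le C_sN_j^{-0.95b}$, and then
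\begin{equation}\label{incr}
|\dot U|_s+|\dot\kappa|+|\dot g|_s\le C_sN_j^{-0.8b}.
\end{equation}
The new error is the sum of the error in Proposition \ref{red}, the Taylor remainder, and the smoothing error. Each is at most $CN_j^{-1.6b}$. So their sum is less than $N_{j+1}^{-b}$ for large $N_0$.

By \eqref{incr} and Cauchy's estimates in $t$, the iterates remain $\delta$-close. The total change of $A$ after the $j$th step is much smaller than $\mu_j$. So $A$ stays inside the domain of each correction of the metric. The choice of $N_0$ involves only finitely many of the constants $C_s$, and these are uniform for large $L$ and $\iota$ close to the inclusion. We choose $N_0$ first, then $L$, then $\iota$. The claim follows.

By \eqref{incr} the iterates converge in $C^\infty$ to a solution $(U,\kappa,g)$ of $\cF=0$ on $\cW_{\tau_0/2}$. The metric $g$ is real analytic and independent of $t$. We can make $|U-U^0|_d$ and $|g-g_*|_d$ as small as we wish.

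\emph{The auxiliary unknowns vanish.} Let $t$ be real. By \eqref{str} and Stokes' theorem, $\int N\sum\kappa_i\Theta_i=0$. On the support of $\chi_0$, the vector $(N_1,N_2,N_3/\ep)$ is close to $(\cos x,\sin x,B)$, and the mean of $B$ in $x$ is close to $r'>0$. Hence $|\kappa_i(t)|\le C|\kappa_0|$.

By \eqref{str} again, the form $\vt\wedge\Psi$ is closed. The map $U$ from $M\times(\R/\frac{2\pi}n\Z)$ to $P$ is homotopic to one that does not depend on $t$. Therefore
\[
\oint dt\int_M\vt(\pa_tU)\sum\kappa_i\Theta_i=0 .
\]
In the model, $\vt_0(\pa_tU)$ has frequency $\pm n$, and its pairing with $\Theta_0$ is a nonzero multiple of $a(t)$, as in Step 4 of Section 6. So the left side is a nonzero multiple of $\kappa_0$, up to an arbitrarily small relative error. Thus $\kappa=0$.

\emph{The embeddings and their volume.} For real $t$ the map $A$ is a diffeomorphism, since $a(t)\psi<1$. Equations \eqref{roll} hold and the periods vanish. So $U^*\mathbf w=d(R_t\circ A)$ for a smooth isometric immersion $R_t$ of $(M,g)$, which we normalize at a point of a head.

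Apply the map $\operatorname{diag}(\ep,\ep,\ep^2)$. On any bounded range of $y$ the immersion is then $C^1$-close, up to a translation, to the model surface. The section of that surface at height $\zeta(y)$ is a convex curve with normal angle $x$ and radius of curvature $\rho(1-a\psi\cos n(x-t))$. For large $|y|$ and on the heads, integrate $U^*\mathbf w$ starting from the head. The weighted estimates show that the immersion is there a small $C^1$ perturbation of a translate of $M$, after the affine rescaling by the local radius and its square. Distant portions lie at different heights. So $R_t$ is an embedding isotopic to the inclusion. Computing the areas of the sections gives
\[
\ep^4\operatorname{Vol}R_t(M)=\pi\int\rho^2\Big(1-\frac{a(t)^2\psi^2}{2(n^2-1)}\Big)d\zeta
\]
up to an error that is uniformly as small as we wish, with $a_1$ fixed. The volume is therefore not constant.

\emph{Analyticity.} For a unit vector $e$ near the normal, $z=R_t\cdot e$ satisfies Darboux's equation $\det\nabla^2z=K(1-|\nabla z|^2)$, whose coefficients are analytic. Where $K>0$ it is elliptic, so $R_t$ is analytic \cite{Mo}.

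The rest of $M$ lies in the images under $A$ of small neighborhoods of the belts. There $U$ is smooth in $y$ and holomorphic in $x$ for $|\im x|<\sigma\tau_0/2$. The images of the circles $y=\mathrm{const}$ are thus analytic curves with analytic Cauchy data. They are not characteristic, since $\sS$ is close to a multiple of $\sS_0$. Let $z_*$ be the local analytic solution with these data, given by the Cauchy--Kovalevskaya theorem. Then $(z-z_*)\circ A$ solves a linear equation of second order, solved for $\pa_y^2$, with zero Cauchy data. The solution and the coefficients are holomorphic in $x$ and continuous in $y$. By Ovsyannikov's uniqueness theorem \cite[\S17]{Tr}, $z=z_*$.

These arguments are uniform in $t$. So the $R_t$ extend, with a common bound, to a fixed complex neighborhood of $M$, and so do their Fourier coefficients in $t$. On an open subset of $M$ where $A$ is the identity, $R_t$ is holomorphic in $t$. There these coefficients decay exponentially. By the two constants theorem, applied along chains of small balls, they decay exponentially on a smaller complex neighborhood of $M$. Hence $R_t(p)$ is analytic in $(p,t)$.
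\end{proof}

\end{document}
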